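\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{introdefinition}[introtheorem]{Definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\FIN}{\mathrm{FIN}}
\newcommand{\PER}{\mathrm{PER}}
\newcommand{\Nil}{\mathrm{Nil}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
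\newcommand{\cP}{\mathcal P}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fL}{\mathfrak L}
\newcommand{\Kbar}{\overline K}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Map}{Map}

\begin{document}

\title[Algebraic $K$-theory of wreath products]{Algebraic $K$-theory of wreath products without the Farrell--Jones hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a formula for the algebraic $K$-theory of $R[H\wr G]$ that is valid for all groups $G$ and $H$ and all rings $R$. It shows that a theorem of Kranz and Nishikawa holds without the Farrell--Jones conjecture for $G$, and it identifies the Nil terms that appear when their assumptions on $R$ are dropped. The main step is to prove that $H\wr G$ always satisfies the Farrell--Jones conjecture relative to $G$, the virtually cyclic subgroups, and finite extensions of finite powers of $H$.
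\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a group $G$, a ring $R$ and a family $\cF$ of subgroups of $G$, there is an \emph{assembly map} \cite{DL}
\[
\cH^G_*(E_\cF G;\mathbb K_R)\to K_*(R[G]).
\]
The \emph{Farrell--Jones conjecture} \cite{FJ} asserts that it is bijective for the family of virtually cyclic subgroups. The conjecture is known for hyperbolic groups and CAT(0)-groups \cite{BLR,BL,Wegner}, among many others, and most computations of $K_*(R[G])$ for infinite $G$ start from it. In this paper we compute the $K$-theory of restricted wreath products $H\wr G=\bigl(\bigoplus_GH\bigr)\rtimes G$ without assuming the conjecture for $G$ or for $H$.

Let $\FIN(G)$ be the $G$-set of finite subsets of $G$, and let $G_F$ be the stabilizer of $F\in\FIN(G)$. Thus $G_\emptyset=G$, and all other $G_F$ are finite. Kranz and Nishikawa \cite[Theorem 4.6]{KN} proved that
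\begin{equation}\label{eq:KN}
K_*(R[H\wr G])\cong\bigoplus_{[F]\in G\backslash\FIN(G)}K_*(I_R[H]^{\otimes F}\rtimes G_F),
\end{equation}
where $R$ is commutative and $I_R[H]$ is the augmentation ideal, under three hypotheses:
\begin{enumerate}
\item[(a)] $G$ satisfies the $K$-theoretic Farrell--Jones conjecture with coefficients;
\item[(b)] $H$ is finite and $|H|$ is invertible in $R$;
\item[(c)] $R$ is regular and the orders of the finite subgroups of $G$ are invertible in $R$.
\end{enumerate}
Their formula is modelled on results for $C^*$-algebras \cite{Li,CEKN}, which assume the Baum--Connes conjecture with coefficients. Their theorem on tensor powers indexed by finite groups has since been extended to localizing motives by Hilman and Ramzi \cite{HR}.

We show that (a) is superfluous, that (b) only affects how the summands are written, and that (c) serves to kill an explicit sum of Nil groups. This sum is indexed by the following set.

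\begin{introdefinition}[Definition \ref{def:per}]
A \emph{periodic configuration} is a pair $(\omega,g)$, where $g\in G$ has infinite order and $\omega\colon G\to H$ is a $g$-invariant function whose support is a nonempty finite union of cosets $\langle g\rangle z$. We identify $(\omega,g)$ with $(\omega^{-1},g^{-1})$ and with $(\omega,g^j)$ for $j\geq1$, and we write $\PER(G,H)$ for the resulting $G$-set.
\end{introdefinition}

The stabilizer $G_c$ of any $c\in\PER(G,H)$ is infinite virtually cyclic. For such a group $V$, let $\Nil_*(R;V)$ be the cokernel of the assembly map for the family of finite subgroups of $V$; for example, $\Nil_*(R;\Z)=NK_*(R)^2$. Let $\Kbar_*(R[H^F\rtimes G_F])$ be the subgroup of $K_*(R[H^F\rtimes G_F])$ consisting of the classes that vanish on all proper subsets of $F$ (Definition \ref{def:reduced}). For $F=\emptyset$ this is $K_*(R[G])$.

\begin{introtheorem}[Theorem \ref{thm:main}]\label{intro:main}
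For all groups $G$ and $H$ and every ring $R$, there is an isomorphism
\[
K_*(R[H\wr G])\cong\bigoplus_{[F]\in G\backslash\FIN(G)}\Kbar_*(R[H^F\rtimes G_F])\ \oplus\bigoplus_{[c]\in G\backslash\PER(G,H)}\Nil_*(R;G_c).
\]
\end{introtheorem}

Under (b), the first sum is the right-hand side of \eqref{eq:KN}. Under (c), the second sum vanishes. We also obtain the exact condition that replaces (c).

\begin{introcorollary}[Corollaries \ref{cor:sharp} and \ref{cor:KN}]
Formula \eqref{eq:KN} holds for every group $G$ as soon as {\rm(b)} and {\rm(c)} hold. In general, for $H\neq1$, the first sum in Theorem \ref{intro:main} is all of $K_n(R[H\wr G])$ if and only if $\Nil_n(R;V)=0$ for every infinite virtually cyclic $V\subseteq G$.
\end{introcorollary}

In particular the formula holds for $R=\Z$, arbitrary $H$ and arbitrary torsion-free $G$, with no Nil terms. For torsion-free $G$ there is also an $L$-theory version (Corollary \ref{cor:torsionfree}). These computations rest on the following unconditional statement.

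\begin{introtheorem}[Theorem \ref{thm:relative}]\label{intro:relative}
For all groups $G$ and $H$, the group $H\wr G$ satisfies the $K$- and $L$-theoretic Farrell--Jones conjecture with coefficients relative to the family generated by the virtually cyclic subgroups and the subgroups $H^F\rtimes G_F$, $F\in\FIN(G)$.
\end{introtheorem}

This also gives information about the conjecture itself.

\begin{introcorollary}[Corollaries \ref{cor:inherit} and \ref{cor:magnus}]
The group $H\wr G$ satisfies the Farrell--Jones conjecture with coefficients if and only if $G$ does and $H\wr Q$ does for every finite subgroup $Q\subseteq G$. For every normal subgroup $N$ of a free group $\mathbb F$, the group $\mathbb F/[N,N]$ satisfies the conjecture with coefficients.
\end{introcorollary}

Relative results of the type of Theorem \ref{intro:relative} are known for relatively hyperbolic groups \cite{BartelsRel} and for acylindrical actions on trees \cite{Knopf}. The results for graph products in \cite{GR,GP} assume the conjecture for the factors.

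Without (a), the reduction to virtually cyclic subgroups of $G$ used in \cite{KN} is not available. We instead write $H\wr G$ as a colimit of graph-wreath products \cite{KM}, which act on finite-dimensional CAT(0) cube complexes. To these we apply the criterion of Bartels--L\"uck and Wegner \cite{BL,Wegner}. There are two difficulties:
\begin{enumerate}
\item the complexes are not locally finite, so their balls are not compact;
\item the actions are not proper, so the usual long thin covers \cite{BLRcover} are not available.
\end{enumerate}
For the first, we shrink a large ball slowly in the directions in which it fails to be compact, and we retract onto the result along a continuous version of the normal cube paths of Niblo--Reeves \cite{NR}. For the second, we place markers along these paths, as in Krieger's marker lemma \cite{Krieger}. The number of local patterns grows exponentially with the radius of the ball, so the markers must be computed from a window that is short compared with the logarithm of this number. The colour reduction of Cole--Vishkin \cite{CV} provides such a rule.

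Our proof uses that $G$ acts freely on the index set of the wreath product. We make no claim about other $G$-sets, or about the Bernoulli shifts on semi-simple algebras in \cite[Theorem 5.8]{KN}.

\section{Assembly maps}\label{sec:assembly}

Rings are associative and unital, and $K$-theory is non-connective. A \emph{family} of subgroups is closed under conjugation and under passing to subgroups. We say that a group $\Lambda$ \emph{satisfies FJ relative to} a family $\cF$ if the assembly map
\[
\cH_*^\Lambda(E_\cF\Lambda;\mathbb K_{\mathcal A})\to K_*(\mathcal A\rtimes\Lambda)
\]
is bijective for every additive category $\mathcal A$ with $\Lambda$-action \cite{BR}. If no family is mentioned, we mean the virtually cyclic subgroups. There is an analogous notion for $L^{\langle-\infty\rangle}$ and additive categories with involution. Every statement about FJ below holds for each of the two versions.

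For a subgroup $U$, let $\cF|_U$ be the family of members of $\cF$ contained in $U$. For a homomorphism $\phi$ into $\Lambda$, let $\phi^*\cF$ be the family of subgroups whose image lies in $\cF$.

\begin{lemma}\label{lem:inherit}
The following hold.
\begin{enumerate}
\item If $\Lambda$ satisfies FJ relative to $\cF$, then each subgroup $U$ satisfies FJ relative to $\cF|_U$.
\item Let $\cF\subseteq\cF'$. If $\Lambda$ satisfies FJ relative to $\cF'$ and each $U\in\cF'$ satisfies FJ relative to $\cF|_U$, then $\Lambda$ satisfies FJ relative to $\cF$.
\item Let $\Lambda$ be a directed colimit of groups $\Lambda_i$, with not necessarily injective structure maps $\phi_i\colon\Lambda_i\to\Lambda$. If each $\Lambda_i$ satisfies FJ relative to $\phi_i^*\cF$, then $\Lambda$ satisfies FJ relative to $\cF$.
\item Virtually abelian groups satisfy FJ, and FJ passes to finite direct products.
\end{enumerate}
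\end{lemma}

\begin{proof}
For (1), (2) and (4) see \cite[Section 4]{BR} and \cite[Section 2]{BFL}. Statement (3) is the argument of \cite{BEL}. For a $\Lambda$-CW-complex $E$, consider the map $\varinjlim\cH_*^{\Lambda_i}(\phi_i^*E)\to\cH_*^\Lambda(E)$. It is bijective on orbits because $K$- and $L$-theory commute with filtered colimits, and hence it is bijective for all $E$. Apply this to a point and to $E_\cF\Lambda$, noting that $\phi_i^*E_\cF\Lambda$ is a model for $E_{\phi_i^*\cF}\Lambda_i$.
\end{proof}

We use the following form of the criterion of Bartels--L\"uck and Wegner. Norms of measures are always $\ell^1$-norms.

\begin{theorem}[{\cite{BL,Wegner}; see \cite[Theorem 2.12]{BartelsICM}}]\label{thm:criterion}
Let $\Lambda$ be a countable group and $\cF$ a family that is closed under overgroups of finite index. Let $\Sigma$ be a $\Lambda$-space, $Z$ a $\Lambda$-set with stabilizers in $\cF$, and $N\geq1$. Suppose that for every finite symmetric $S\subseteq\Lambda$ containing $1$, every $q\geq0$ and every $\varepsilon>0$ there exist
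\begin{enumerate}
\item a compact subspace $X\subseteq\Sigma$ of dimension at most $N$ which is homeomorphic to a retract of a Euclidean space;
\item a homotopy $(\beta_t)_{t\in[0,1]}$ of $\Sigma$ with $\beta_1=\id$, $\beta_0(\Sigma)=X$, $\beta_t|_X=\id$ and $\beta_t\beta_{t'}=\beta_{tt'}$;
\item a continuous map $f$ from $X$ to the probability measures on $Z$ with support of size at most $N$,
\end{enumerate}
such that for all $y\in X$, $\lambda_i\in S$ and $t_i\in[0,1]$ we have
\begin{equation}\label{eq:almost}
\bigl\|f(\beta_0\lambda_q\beta_{t_q}\lambda_{q-1}\cdots\beta_{t_1}\lambda_0y)-\lambda_q\cdots\lambda_0f(y)\bigr\|\leq\varepsilon.
\end{equation}
Then $\Lambda$ satisfies FJ relative to $\cF$.
\end{theorem}

The argument of $f$ in \eqref{eq:almost} defines a homotopy coherent action on $X$ by \cite[Remark 2.2]{Wegner}. Letting $S$ and $q$ increase and $\varepsilon$ tend to zero gives the finitely $\cF$-amenable sequence of actions required in \cite{BartelsICM}.

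Finally, let $V$ be virtually cyclic and let $\underline EV$ be its classifying space for finite subgroups. By \cite[Theorem 1.3]{BartelsDomain}, the map
\begin{equation}\label{eq:nil}
\cH_n^V(\underline EV;\mathbb K_R)\to K_n(R[V])
\end{equation}
is split injective for every ring $R$. We denote its cokernel by $\Nil_n(R;V)$. It vanishes if $R$ is regular and the orders of the finite subgroups of $V$ are invertible in $R$ \cite[Proposition 2.14]{LR}. For finite $Q$, the Bass--Heller--Swan theorem gives $\Nil_n(R;Q\times\Z)\cong NK_n(R[Q])^2$.

\section{Periodic configurations}\label{sec:per}

From now on $G$ and $H$ are arbitrary groups. The support of a function $G\to H$ is the set where it differs from $1$. Let $B=H^{(G)}$ be the group of finitely supported functions, with $(gb)(z)=b(g^{-1}z)$. Put
\[
W=H\wr G=B\rtimes G,\qquad W_F=H^F\rtimes G_F\quad(F\in\FIN(G)),
\]
and let $\pi\colon W\to G$ be the projection. The group $W$ acts on $\Map(G,H)$ by $(b,g)\xi=b\cdot g\xi$. The subgroup $B$ acts freely, and the $W$-orbit of the constant function $1$ is $B\cong W/G$.

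We use three families $\cF_0\subseteq\cF\subseteq\cF'$ of subgroups of $W$:
\begin{itemize}
\item $\cF_0$ consists of the subgroups that are conjugate into some $W_F$, including $W_\emptyset=G$;
\item $\cF$ consists of $\cF_0$ and the virtually cyclic subgroups;
\item $\cF'$ consists of the subgroups that are virtually cyclic, or are conjugate into $G$, or have finite image in $G$.
\end{itemize}

\begin{lemma}\label{lem:families}
Every finitely generated subgroup of $W$ with finite image in $G$ lies in $\cF_0$. The family $\cF'$ is closed under overgroups of finite index.
\end{lemma}

\begin{proof}
A subgroup with generators $(b_i,g_i)$ and finite image $Q$ is contained in $W_F$ for $F=Q\cdot\bigcup_i\supp b_i$. For the second statement, the only case to consider is that of a group $U$ with an infinite normal subgroup of finite index that is conjugate into $G$. This subgroup fixes exactly one point of $B=W/G$, so $U$ fixes that point too.
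\end{proof}

\begin{definition}\label{def:per}
Consider pairs $(\omega,g)$, where $g\in G$ has infinite order and $\omega\colon G\to H$ is a $g$-invariant function whose support is a nonempty finite union of cosets $\langle g\rangle z$. Let $\PER(G,H)$ be the set of these pairs modulo the equivalence relation generated by $(\omega,g)\sim(\omega^{-1},g^{-1})$ and $(\omega,g)\sim(\omega,g^j)$ for $j\geq1$. The group $G$ acts by $\gamma[\omega,g]=[\gamma\omega,\gamma g\gamma^{-1}]$.
\end{definition}

The stabilizer $G_c$ of $c=[\omega,g]$ contains $g$ and acts freely on $\supp\omega$. Since $\langle g\rangle$ has finitely many orbits there, it has finite index in $G_c$. So $G_c$ is infinite virtually cyclic.

Let $w=(b,g)\in W$, where $g$ has infinite order. The function
\[
\xi_w(z)=b(z)\,b(g^{-1}z)\,b(g^{-2}z)\cdots
\]
is the unique fixed point of $w$ in $\Map(G,H)$ such that, for each $z$, we have $\xi_w(g^{-j}z)=1$ for all large $j$. Uniqueness gives $\xi_{w^j}=\xi_w$ for $j\geq1$ and $\xi_{vwv^{-1}}=v\xi_w$ for $v\in W$. Put
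\[
\omega_w=(\xi_{w^{-1}})^{-1}\cdot\xi_w .
\]
Both $\xi_w$ and $\xi_{w^{-1}}$ solve $\xi=b\cdot g\xi$ and are supported in $\langle g\rangle\supp b$. Hence $\omega_w$ is $g$-invariant and supported on finitely many cosets of $\langle g\rangle$. Moreover
\begin{equation}\label{eq:omega}
\omega_{w^j}=\omega_w\ \ (j\geq1),\qquad \omega_{w^{-1}}=\omega_w^{-1},\qquad \omega_{vwv^{-1}}=\pi(v)\omega_w .
\end{equation}

Let $\cC$ be the set of commensurability classes $[w]$ of subgroups $\langle w\rangle\subseteq W$ for which $\pi(w)$ has infinite order. The group $W$ acts on $\cC$ by conjugation. Let $\cC^\times$ be the invariant subset on which $\omega_w\neq1$.

\begin{lemma}\label{lem:commensurator}
Let $[w]\in\cC$.
\begin{enumerate}
\item If $\omega_w=1$, then the stabilizer $W_{[w]}$ is conjugate into $G$. If $w$ is conjugate into $G$, then $\omega_w=1$.
\item The map $[w]\mapsto c=[\omega_w,\pi(w)]$ induces a bijection $W\backslash\cC^\times\to G\backslash\PER(G,H)$. For $[w]\in\cC^\times$, the projection $\pi$ maps $W_{[w]}$ isomorphically onto $G_c$.
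\end{enumerate}
In particular, all stabilizers of $\cC$ lie in $\cF$.
\end{lemma}

\begin{proof}
(1) The function $\xi_w$ is trivial near the negative end of each $\langle g\rangle$-orbit, and $\xi_{w^{-1}}$ is trivial near the positive end. So if $\omega_w=1$, then $\xi_w=\xi_{w^{-1}}$ lies in $B$. An element of $W_{[w]}$ conjugates a positive power of $w$ to a nonzero power of $w$, and therefore fixes this point of $W/G$. For $w\in G$ we have $\xi_w=\xi_{w^{-1}}=1$, and the second assertion follows from \eqref{eq:omega}.

(2) By \eqref{eq:omega} the map $\cC^\times\to\PER(G,H)$ is well defined and $\pi$-equivariant. It suffices to show that it is onto and that $B$ acts simply transitively on each fibre.

Given $(\omega,g)$, let $b$ be the restriction of $\omega$ to a set of representatives for the $\langle g\rangle$-orbits in its support. Then $w=(b,g)$ satisfies $\omega_w=\omega$. So the map is onto.

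Suppose that $[w]$ and $[w']$ have the same image. After passing to nonzero powers, we may assume $\pi(w)=\pi(w')$ and $\omega_w=\omega_{w'}$. Then
\[
b:=\xi_{w'}\cdot(\xi_w)^{-1}=\xi_{w'^{-1}}\cdot(\xi_{w^{-1}})^{-1}
\]
is supported on finitely many orbits and is trivial near both ends of each. So $b\in B$. The elements $bwb^{-1}$ and $w'$ have the same image in $G$ and both fix $\xi_{w'}$, so they are equal.

Finally, if $b\in B$ fixes $[w]$, then $bw^ib^{-1}=w^j$ for some $i\geq1$ and $j\ne0$. Applying $\pi$ gives $i=j$. Hence $b\xi_w=\xi_w$ and $b=1$.
\end{proof}

\section{The relative Farrell--Jones theorem}\label{sec:relative}

The aim of this section is the following result.

\begin{theorem}\label{thm:relative}
For all groups $G$ and $H$, the group $W=H\wr G$ satisfies FJ relative to $\cF$, in both $K$- and $L$-theory.
\end{theorem}

We may assume $H\neq1$. We first introduce the cube complexes, and then construct the data required by Theorem \ref{thm:criterion} in a sequence of lemmas.

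Fix finitely generated subgroups $G_0\subseteq G$ and $1\neq H_0\subseteq H$, and a finite symmetric set $D\subseteq G_0\setminus\{1\}$. Join $z,z'\in G_0$ by an edge if $z^{-1}z'\in D$. Let $P$ be the graph product over this graph of copies of $H_0$, and put $\Lambda=P\rtimes G_0$. This is a countable group with an obvious homomorphism $\phi\colon\Lambda\to W$. As $(G_0,H_0,D)$ increases, the groups $\Lambda$ form a directed system with colimit $W$.

For a clique $\sigma$ of the graph, possibly empty, let $P_\sigma\cong H_0^\sigma$ be the corresponding subgroup of $P$. The Davis complex $\Sigma$ has the cosets $uP_\sigma$, $u\in P$, as vertices. For cliques $\sigma\subseteq\sigma'$, the vertices $uP_{\sigma''}$ with $\sigma\subseteq\sigma''\subseteq\sigma'$ span a cube. This is a CAT(0) cube complex \cite{Davis,Meier}; the case of an infinite graph follows by taking the union over finite subgraphs. Its dimension is at most $d=|D|+1$. The group $\Lambda$ acts by $(u,g)\cdot u'P_\sigma=u\,g(u')P_{g\sigma}$, and $\phi$ maps vertex stabilizers to members of $\cF_0$.

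Label the edge from $uP_\sigma$ to $uP_{\sigma\cup\{z\}}$ by $z$. Opposite edges of a square have the same label, so every halfspace $h$ has a label $z(h)\in G_0$. Transverse halfspaces have different labels, and $z(\lambda h)=\pi\phi(\lambda)\,z(h)$.

\begin{lemma}\label{lem:stabilizer}
If $\lambda\in\Lambda$ stabilizes a halfspace with label $z$, then $\phi(\lambda)\in H^{zD}\subseteq B$.
\end{lemma}

\begin{proof}
Since $\lambda$ fixes the label, it lies in $P$. For an edge from $uP_\sigma$ to $uP_{\sigma\cup\{z\}}$ we have $\sigma\subseteq zD$, so the class of $\phi(u)$ in the group $B/H^{zD}$ is well defined. Opposite edges of a square give the same class. The class is thus an invariant of the hyperplane, and $\lambda$ multiplies it by $\phi(\lambda)$.
\end{proof}

Let $Z_0$ be the disjoint union of $\FIN(G)\setminus\{\emptyset\}$ and $\cC$. It is a $W$-set with stabilizers in $\cF'$ by Lemma \ref{lem:commensurator}, and $\Lambda$ acts on it through $\phi$. The next lemma assigns points of $Z_0$ to long sequences of halfspaces, in such a way that the point changes rarely when the sequence is shifted.

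\begin{lemma}[Markers]\label{lem:markers}
For every $r\geq1$ there are positive integers $L(M)$ with $L(M)/\log M\to0$ as $M\to\infty$ and with the following property. Let $\cE$ be a set of at most $M$ halfspaces and put $L=L(M)$. Then there is a $\Lambda$-equivariant map
\[
\kappa\colon\Lambda\cdot\cE^{L+1}\to Z_0
\]
such that for every $(h_0,\dots,h_{L+r})\in\cE^{L+r+1}$, the points $\kappa(h_j,\dots,h_{j+L})$ with $0\leq j\leq r$ take at most four values.
\end{lemma}

\begin{proof}
Put $m=r(r+|D|^2+2)$. Let $(h_j)_{j\in\Z}$ be a sequence in $\cE$ or in a translate of $\cE$. We define points $\kappa_j\in Z_0$ by a rule that commutes with $\Lambda$ and with the shift, and that only inspects the $h_i$ with $|i-j|\leq L/2$. Applying the rule at the midpoint of a tuple then defines $\kappa$.

Call a position $j$ \emph{periodic} if there are $1\leq p\leq r$ and $\lambda\in\Lambda$ with
\begin{equation}\label{eq:periodic}
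\lambda h_i=h_{i+p}\qquad\text{for }j\leq i\leq j+m.
\end{equation}
In this case put $w=\phi(\lambda)$ and $g=\pi(w)$, and define
\[
\alpha_j=\begin{cases}[w]\in\cC&\text{if $g$ has infinite order,}\\
\langle g\rangle\cdot\{z(h_j),\dots,z(h_{j+p-1})\}\in\FIN(G)&\text{if $g$ has finite order.}\end{cases}
\]

\begin{claim}
If $j\leq j'\leq j+r$ are periodic, then $\alpha_j=\alpha_{j'}$, for any choices of $(p,\lambda)$ and $(p',\lambda')$.
\end{claim}

Iterating \eqref{eq:periodic} gives
\[
\lambda^{p'}h_i=h_{i+pp'}=\lambda'^{\,p}h_i\qquad\text{for }i\in I:=[j',\,j'+r(|D|^2+1)].
\]
Comparing labels, we get $g^{p'}=g'^{\,p}$. So the orders of $g$ and $g'$ are both finite or both infinite.

Suppose they are finite. Then $\alpha_j$ is the set of values of the sequence $(z_i)_{i\in\Z}$ which satisfies $z_{i+p}=gz_i$ and agrees with $z(h_i)$ on $[j,j+m]$. The same holds for $\alpha_{j'}$. Both sequences satisfy $z_{i+pp'}=g^{p'}z_i$, and they agree at $pp'$ consecutive positions. Hence they coincide.

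Suppose the orders are infinite, and put $z=z(h_{j'})$. At most $|D|^2$ integers $e$ satisfy $g^ezD\cap zD\neq\emptyset$, so the intersection is empty for some $1\leq e\leq|D|^2+1$. The element $\lambda'^{-p}\lambda^{p'}$ fixes $h_{j'}$ and $h_{j'+ep}$, whose labels are $z$ and $g^ez$. By Lemma \ref{lem:stabilizer}, its image in $W$ is trivial. Thus $w^{p'}=w'^{\,p}$, and the claim is proved.

We next colour the positions. Number the $\Lambda$-orbits that meet $\cE^{m+1}$ by binary strings of a common length $O(\log M)$; here and below the constants depend only on $r$ and $D$. Let $\gamma(j)$ be the string of the orbit of $(h_j,\dots,h_{j+m})$. If $j$ is not periodic, then
\begin{equation}\label{eq:proper}
\gamma(j)\neq\gamma(j+p)\qquad\text{for }1\leq p\leq r.
\end{equation}
Following \cite{CV,GPS}, we replace a colouring $\gamma$ by strings of length $l$ with a new colouring $\gamma'$. The colour $\gamma'(j)$ is a list with one entry for each $1\leq p\leq r$. This entry records the first place at which $\gamma(j)$ and $\gamma(j+p)$ differ, together with the digit of $\gamma(j)$ at that place. It is blank if they agree. There are at most $(2l+1)^r$ new colours. If $\gamma(j)\neq\gamma(j+p)$, then $\gamma'(j)$ and $\gamma'(j+p)$ differ in their $p$-th entries. So \eqref{eq:proper} is preserved. We encode the new colours in binary and do this once more. The result is a colouring with $M_2=O((\log\log M)^r)$ colours which satisfies \eqref{eq:proper} at all non-periodic positions. The colour of $j$ depends only on $h_j,\dots,h_{j+m+2r}$.

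Now go through the $M_2$ colours in a fixed order. At each stage, \emph{mark} every non-periodic position of the current colour that has distance more than $r$ from all positions marked at earlier stages. By \eqref{eq:proper}, distinct marked positions have distance more than $r$. Every non-periodic position is within distance $r$ of a marked one.

If $[j-r,j+r]$ contains a marked position, let $i$ be the least one and put $\kappa_j=\{z(h_i)\}$. Otherwise $j$ is periodic, and we put $\kappa_j=\alpha_j$. This rule is equivariant, and it only inspects positions within distance $rM_2+m+2r$ of $j$. So we may take $L(M)=2(rM_2+m+2r)$.

As $j$ runs through $r+1$ consecutive positions, the first case involves at most three marked positions. By the claim, the second case gives at most one value.
\end{proof}

We turn to the geometry of $\Sigma$. Fix a vertex $o$, and let $\fH$ be the set of halfspaces that do not contain $o$. For any halfspace $h$, let $x_h\colon\Sigma\to[0,1]$ be the function that is affine on cubes and equals the indicator function of $h$ on vertices. We use the standard description of a CAT(0) cube complex by its halfspaces \cite{Sageev,Roller}. The map $y\mapsto(x_h(y))_{h\in\fH}$ identifies $\Sigma$ with the set of finitely supported functions $x\colon\fH\to[0,1]$ such that
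\begin{enumerate}
\item[(i)] any two halfspaces in the support intersect;
\item[(ii)] $x_h=1$ whenever $h\supsetneq k$ and $x_k>0$.
\end{enumerate}
We write $\supp(y)\subseteq\fH$ for the support of this function. Two halfspaces in $\supp(y)$ are nested or transverse, and at most $d$ halfspaces can be pairwise transverse. For finite $\cE$, the points with $\supp(y)\subseteq\cE$ form a finite subcomplex $\Sigma(\cE)$.

For any halfspace $h$, define
\[
t_h(y)=\max\Bigl\{\sum_ix_{h_i}(y)\;:\;h\supseteq h_1\supsetneq h_2\supsetneq\cdots\Bigr\},
\qquad \hgt(y)=\max_{h\in\fH}t_h(y).
\]
Only finitely many halfspaces contained in $h$ contribute, and an empty maximum is $0$. Property (ii) holds for arbitrary halfspaces, so
\begin{equation}\label{eq:t}
t_{\lambda h}(\lambda y)=t_h(y),\qquad t_h=x_h+\max_{k\subsetneq h}t_k,\qquad x_h=\min\{1,t_h\}.
\end{equation}
In particular, $t_h(y)\geq t_k(y)+1$ if $k\subsetneq h$ and $t_k(y)>0$. If $t_h(y)>1$, then equality holds for some $k\subsetneq h$. We write $s_+=\max\{s,0\}$.

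\begin{lemma}\label{lem:flow}
For $y\in\Sigma$ and $s\geq0$ there is a unique point $\psi_s(y)$ with
\[
t_h(\psi_sy)=(t_h(y)-s)_+\qquad\text{for all }h\in\fH.
\]
The maps $\psi_s$ form a continuous semiflow that contracts each $\Sigma(\cE)$ within itself to $o$.
\end{lemma}

\begin{proof}
By \eqref{eq:t} the coordinates must be $x'_h=\min\{1,(t_h(y)-s)_+\}$. Their support lies in $\supp(y)$, which gives (i). If $h\supsetneq k$ and $x'_k>0$, then $t_h(y)>s+1$, which gives (ii). So they define a point $y'$.

We compute $t_h(y')$ by induction over $\supp(y)$, starting with the smallest halfspaces. Put $v=\max_{k\subsetneq h}t_k(y)$. If $v>s$, then $t_h(y')=1+v-s=t_h(y)-s$. If $v\leq s$, then $t_h(y)\leq1+s$ and $t_h(y')=x'_h=(t_h(y)-s)_+$. The remaining statements follow from the formula for $x'_h$.
\end{proof}

The next lemma applies the markers to the halfspaces that a flow line crosses.

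\begin{lemma}\label{lem:nu}
Let $r,\cE,L,\kappa$ be as in Lemma \ref{lem:markers}, and put $T=L+r$. There is a continuous map $\nu$ from $\Sigma(\cE)$ to the nonnegative measures on $Z_0$ such that
\begin{enumerate}
\item the support of $\nu(y)$ has at most $4d(d+1)$ points;
\item $\|\nu(y)\|\geq r$ if $\hgt(y)\geq T+r$;
\item $\|\nu(\psi_sy)-\nu(y)\|\leq2ds$;
\item $\|\nu(\lambda y)-\lambda\nu(y)\|\leq|\fH\mathbin\triangle\lambda\fH|$ if $\lambda\in\Lambda$ and $y,\lambda y\in\Sigma(\cE)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\theta\geq0$ define the \emph{layer}
\[
\fL_\theta(y)=\{h\in\fH:\theta<t_h(y)\leq\theta+1\}.
\]
By \eqref{eq:t} its members are not nested, so they are pairwise transverse. Hence there are at most $d$ of them, and their labels are distinct. Also by \eqref{eq:t}, the layer is nonempty for $\theta<\hgt(y)$.

Fix a total order on the set $G_0$. For $\theta\geq1$ and $h\in\fL_\theta(y)$, there is at least one $k\subsetneq h$ in $\fL_{\theta-1}(y)$. The one for which $z(h)^{-1}z(k)$ is least is called the \emph{successor} of $h$. Every halfspace contained in $h$ lies in $\fH$, so this choice does not involve $o$ and is compatible with the action of $\Lambda$.

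For $\theta\geq T$ and $h\in\fL_\theta(y)$, let $h=h_0,h_1,\dots,h_T$ be the iterated successors, so that $h_i\in\fL_{\theta-i}(y)\subseteq\cE$. Put $\kappa_\theta(y,h)=\kappa(h_r,\dots,h_{r+L})$ and
\[
\nu(y)=\int_T^{T+r}\sum_{h\in\fL_\theta(y)}\delta_{\kappa_\theta(y,h)}\,d\theta .
\]
A small change of $y$ in $\Sigma(\cE)$ changes the layers only for $\theta$ in a set of small measure. So $\nu$ is continuous.

Statement (2) holds because the layers are nonempty. Since $\fL_\theta(\psi_sy)=\fL_{\theta+s}(y)$, the measure $\nu(\psi_sy)$ is the integral of the same function over $[T+s,T+r+s]$. This gives (3). The halfspaces in $\fH\cap\lambda\fH$ contribute equally to $\nu(\lambda y)$ and to $\lambda\nu(y)$. Any other halfspace contributes mass at most $1$, since it belongs to $\fL_\theta$ only for $\theta$ in an interval of length at most $1$. This gives (4).

For (1), note that each $t_h(y)$ is congruent modulo $\Z$ to $0$ or to one of the at most $d$ coordinates of $y$ in $(0,1)$. Thus $[T,T+1)$ splits into at most $d+1$ intervals such that, as $\theta$ varies in one of them, all layers $\fL_{\theta+i}(y)$ with $i\in\Z$ and $\theta+i\geq0$ are constant. Fix $\theta$ in one such interval. Let $0\leq i<r$ and $h\in\fL_{\theta+i}(y)$. The $i$-th successor $k_0$ of $h$ lies in $\fL_\theta(y)$. If $k_0,\dots,k_T$ are its iterated successors, then
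\[
\kappa_{\theta+i}(y,h)=\kappa(k_{r-i},\dots,k_{r-i+L}).
\]
There are at most $d$ choices of $k_0$, and each gives at most four values by Lemma \ref{lem:markers}.
\end{proof}

It remains to choose the compact space. Let $S\subseteq\Lambda$ be finite and symmetric with $1\in S$. Let $\cE_0$ be the finite set of halfspaces that contain exactly one of $o$ and $\lambda o$ for some $\lambda\in S$, and put $C=|\cE_0|+1$. For $\lambda\in S$ we have $\fH\mathbin\triangle\lambda\fH\subseteq\cE_0$, and therefore
\begin{equation}\label{eq:move}
|\hgt(\lambda y)-\hgt(y)|\leq C,\qquad \supp(\lambda y)\subseteq\lambda\supp(y)\cup\cE_0 .
\end{equation}
For a halfspace $h$, let $|h|$ be the least $j\geq0$ with $h\in S^j\cE_0$, or $\infty$ if there is none. Given $n\geq1$ and $0<\eta\leq1$, define
\[
a(h)=(n-\eta|h|)_+,\qquad \tau(y)=\max_{h\in\fH}\,(t_h(y)-a(h))_+,\qquad X=\tau^{-1}(0).
\]

\begin{lemma}\label{lem:X}
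The space $X$ and the homotopy $\beta_t(y)=\psi_{(1-t)\tau(y)}(y)$ satisfy conditions {\rm(1)} and {\rm(2)} of Theorem \ref{thm:criterion}, with $\dim X\leq d$. For $\lambda\in S$ and $y\in\Sigma$ we have
\[
\tau(\lambda y)\leq\tau(y)+C,\qquad\text{and}\qquad \tau(\lambda y)\leq\tau(y)+\eta\quad\text{if }\hgt(y)+C\leq n.
\]
\end{lemma}

\begin{proof}
The function $\tau$ is continuous, and $\tau(\psi_sy)=(\tau(y)-s)_+$ by Lemma \ref{lem:flow}. This gives condition (2). The set $X$ lies in $\Sigma(S^{\lceil n/\eta\rceil}\cE_0)$, which is a finite contractible complex and hence a retract of a Euclidean space. The map $\beta_0$ retracts this complex onto $X$. This gives condition (1).

Let $h\in\fH$. If $h\in\lambda\fH$, then $|a(h)-a(\lambda^{-1}h)|\leq\eta$ implies
\[
t_h(\lambda y)-a(h)\leq t_{\lambda^{-1}h}(y)-a(\lambda^{-1}h)+\eta\leq\tau(y)+\eta .
\]
Otherwise $h\in\cE_0$. Then $a(h)=n$, and $t_h(\lambda y)-a(h)\leq\hgt(y)+C-n$ by \eqref{eq:move}. Since $\hgt(y)\leq n+\tau(y)$, both estimates follow.
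\end{proof}

So the retraction moves points of small height very little. Points of large height may move by a bounded amount, but for those we can use $\nu$, which is insensitive to such moves after normalization.

\begin{proof}[Proof of Theorem \ref{thm:relative}]
We first show that $\Lambda$ satisfies FJ relative to $\phi^*\cF'$. This family is closed under overgroups of finite index by Lemma \ref{lem:families}. We apply Theorem \ref{thm:criterion} with $N=2^d+4d(d+1)$, and with $Z$ the disjoint union of $Z_0$ and the vertex set of $\Sigma$.

Let $S$, $q$ and $\varepsilon$ be given, and let $\cE_0$ and $C$ be as above. Choose an integer $r\geq1$ and $0<\eta\leq1$ such that
\begin{equation}\label{eq:choice}
(q+1)\Bigl(\frac{4C}r+\frac{6d(q+1)C}r+2d(q+1)\eta\Bigr)\leq\varepsilon .
\end{equation}
For $n\geq1$ put $\cE=S^{\lceil n/\eta\rceil+q+1}\cE_0$. There is an integer $A\geq1$, independent of $n$, with $|\cE|\leq2^{An}$. Apply Lemmas \ref{lem:markers} and \ref{lem:nu} with $M=2^{An}$. Then $T=L(2^{An})+r=o(n)$. So we can fix $n$ with
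\begin{equation}\label{eq:n}
n\geq T+2r+2C'+C,\qquad\text{where }C'=(q+1)(q+2)C.
\end{equation}
Let $X$ and $\beta$ be as in Lemma \ref{lem:X}.

For $y\in\Sigma$, let $\mu(y)$ be the product probability measure with barycentre $y$ on the vertices of a cube containing $y$. The map $\mu$ is continuous and $\Lambda$-equivariant, and $\mu(y)$ has at most $2^d$ atoms. Along the flow at most $d$ coordinates move at a time, each with speed at most $1$. Hence $\|\mu(\psi_sy)-\mu(y)\|\leq2ds$. For $y\in\Sigma(\cE)$ define
\begin{gather*}
\chi(y)=\min\bigl\{1,(\hgt(y)-T-r)_+/r\bigr\},\\
f(y)=(1-\chi(y))\,\mu(y)+\chi(y)\,\frac{\nu(y)}{\|\nu(y)\|},
\end{gather*}
where the last term is zero if $\chi(y)=0$. By Lemma \ref{lem:nu}, $f$ is continuous and its values are probability measures with at most $N$ atoms. Since $\|\nu\|\geq r$ wherever $\chi>0$, we have
\begin{multline*}
\|f(y')-\lambda f(y)\|\leq2|\chi(y')-\chi(y)|\\
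+(1-\chi(y'))\|\mu(y')-\lambda\mu(y)\|+\frac2r\|\nu(y')-\lambda\nu(y)\|
\end{multline*}
for all $y,y'\in\Sigma(\cE)$ and $\lambda\in\Lambda$. Together with Lemma \ref{lem:nu} and \eqref{eq:move}, this gives
\begin{align}
\|f(\lambda y)-\lambda f(y)\|&\leq4C/r&&(\lambda\in S,\ y,\lambda y\in\Sigma(\cE)),\label{eq:f1}\\
\|f(\psi_sy)-f(y)\|&\leq6ds/r+2ds\,(1-\chi(\psi_sy))&&(y\in\Sigma(\cE)).\label{eq:f2}
\end{align}

The point at which $f$ is evaluated in \eqref{eq:almost} is the last term $y_{q+1}$ of a sequence
\[
y_0=y\in X,\qquad y_{i+1}=\psi_{s_i}(\lambda_iy_i),\qquad0\leq s_i\leq\tau(\lambda_iy_i)\qquad(0\leq i\leq q).
\]
By \eqref{eq:move} and the choice of $\cE$, all $y_i$ and $\lambda_iy_i$ lie in $\Sigma(\cE)$. Lemma \ref{lem:X} gives $\tau(y_i)\leq iC$ and $s_i\leq(q+1)C$. Consequently $|\hgt(y_i)-\hgt(y_0)|\leq C'$ for all $i$. There are two cases.
\begin{itemize}
\item If $\hgt(y_0)\geq T+2r+C'$, then $\chi(y_i)=1$ for all $i$.
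\item Otherwise \eqref{eq:n} gives $\hgt(y_i)+C\leq n$ for all $i$. The second estimate of Lemma \ref{lem:X} then gives $\tau(y_i)\leq i\eta$ and $s_i\leq(q+1)\eta$.
\end{itemize}
In both cases $s_i(1-\chi(y_{i+1}))\leq(q+1)\eta$. By \eqref{eq:f1}, \eqref{eq:f2} and \eqref{eq:choice},
\[
\|f(y_{i+1})-\lambda_if(y_i)\|\leq\frac\varepsilon{q+1}.
\]
Summing over $i$ proves \eqref{eq:almost}. Hence $\Lambda$ satisfies FJ relative to $\phi^*\cF'$.

By Lemma \ref{lem:inherit}(3), $W$ satisfies FJ relative to $\cF'$. A group $U\in\cF'\setminus\cF$ has finite image in $G$. By Lemma \ref{lem:families} it is a directed union of members of $\cF_0$, so it satisfies FJ relative to $\cF|_U$ by Lemma \ref{lem:inherit}(3). The theorem now follows from Lemma \ref{lem:inherit}(2).
\end{proof}

\begin{corollary}\label{cor:inherit}
The group $H\wr G$ satisfies FJ if and only if $G$ does and $H\wr Q$ does for every finite subgroup $Q\subseteq G$.
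\end{corollary}

\begin{proof}
The groups $G$ and $H\wr Q$ embed in $H\wr G$. Conversely, for $F\neq\emptyset$ the finite group $G_F$ acts freely on $F$, so $W_F$ embeds in a finite power of $H\wr G_F$. Apply Theorem \ref{thm:relative} and Lemma \ref{lem:inherit}.
\end{proof}

\begin{corollary}\label{cor:magnus}
Let $\mathbb F$ be a free group and $N$ any normal subgroup. Then $\mathbb F/[N,N]$ satisfies FJ.
\end{corollary}

\begin{proof}
Put $G=\mathbb F/N$ and $H=\mathbb F/[\mathbb F,\mathbb F]$. Then $B$ is the group of $1$-chains of the Cayley graph of $G$ with respect to a basis of $\mathbb F$. The Magnus embedding \cite{Magnus} identifies $U=\mathbb F/[N,N]$ with a subgroup of $H\wr G$ whose elements $(b,g)$ satisfy $\partial b=g-1\in\Z[G]$.

If such an element fixes $b'\in B=W/G$, then $b+gb'=b'$, so $g$ fixes $1+\partial b'\in\Z[G]$. This element has augmentation $1$, so its stabilizer in $G$ is finite. Hence $U$ meets each conjugate of $G$ in a finite group. The groups $W_F$ with $F\neq\emptyset$ are virtually abelian. Thus every member of $\cF|_U$ is virtually abelian, and we conclude by Theorem \ref{thm:relative} and Lemma \ref{lem:inherit}.
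\end{proof}

\section{$K$-theory of wreath products}\label{sec:K}

Fix a ring $R$, and write $\cH_*^W(-)$ for $\cH_*^W(-;\mathbb K_R)$. By Theorem \ref{thm:relative} we have to compute $\cH_*^W(E_\cF W)$. We first treat the smaller family $\cF_0$ and then add the remaining virtually cyclic subgroups.

\begin{definition}\label{def:reduced}
Let $Q$ be a finite group acting on a finite set $F$. For $T\subseteq F$, let $Q_T$ be the setwise stabilizer, and let
\[
\rho_T\colon K_*(R[H^F\rtimes Q])\to K_*(R[H^F\rtimes Q_T])\to K_*(R[H^T\rtimes Q_T])
\]
be restriction to a subgroup of finite index, followed by the map induced by the projection. We define
\[
\Kbar_*(R[H^F\rtimes Q])=\bigcap_{T\subsetneq F}\ker\rho_T .
\]
For $F=\emptyset$ we allow any group $Q$ and put $\Kbar_*(R[Q])=K_*(R[Q])$.
\end{definition}

\begin{lemma}\label{lem:moebius}
Let $Q$ be a finite group acting on a finite set $F$. The maps $\iota_T$ induced by the inclusions give an isomorphism
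\[
\bigoplus_{[T]\in Q\backslash\FIN(F)}\Kbar_*(R[H^T\rtimes Q_T])\xrightarrow{\ \cong\ }K_*(R[H^F\rtimes Q]).
\]
\end{lemma}

\begin{proof}
Let $u\in\Kbar_*(R[H^T\rtimes Q_T])$ and $U\subseteq F$. By the double coset formula, $\rho_U\iota_T(u)$ is a sum with one term for each $Q_U$-orbit of translates $T'$ of $T$. To obtain this term, we conjugate $u$ to a class $u'$ for $H^{T'}\rtimes Q_{T'}$, restrict to $H^{T'}\rtimes(Q_{T'}\cap Q_U)$, project to $H^{T'\cap U}\rtimes(Q_{T'}\cap Q_U)$, and induce. The group $Q_{T'}\cap Q_U$ stabilizes $T'\cap U$, so the term factors through $\rho_{T'\cap U}(u')$. It therefore vanishes unless $T'\subseteq U$. We conclude that
\begin{equation}\label{eq:triangular}
\rho_T\iota_T(u)=u,\qquad\rho_U\iota_T(u)=0\quad\text{if $|U|\leq|T|$ and $[U]\neq[T]$.}
\end{equation}
Injectivity follows by applying $\rho_T$ for a nonzero component with $|T|$ minimal.

For surjectivity, suppose that $v\in K_*(R[H^F\rtimes Q])$ satisfies $\rho_U(v)=0$ for all $|U|<j$. Let $|T|=j$. For $U\subsetneq T$, the class $\rho_U\rho_T(v)$ is a restriction of $\rho_U(v)$. Hence $\rho_T(v)\in\Kbar_*(R[H^T\rtimes Q_T])$. By \eqref{eq:triangular}, the class
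\[
v-\sum_{[T],\ |T|=j}\iota_T\rho_T(v)
\]
is killed by all $\rho_U$ with $|U|\leq j$; here we use that the maps $\rho_U$ for $U$ in one orbit differ by conjugation. Starting from $j=0$, we reach $j=|F|$ after finitely many steps. Since $\rho_F=\id$, the last remainder is zero.
\end{proof}

For a group $Q$ acting on a set $\Omega$, let $\cP(\Omega)$ be the poset of functions $\zeta\colon\Omega\to H\sqcup\{*\}$ that equal $1$ almost everywhere. The order is pointwise, where $*$ lies above all elements of $H$ and these are pairwise incomparable. We identify posets with their order complexes. The group $H^{(\Omega)}\rtimes Q$ acts on $\cP(\Omega)$, with $H$ acting on $H\sqcup\{*\}$ by left multiplication and fixing $*$. Each vertex is a translate of some $\zeta_F$, where $\zeta_F$ equals $*$ on the finite set $F$ and $1$ elsewhere. The stabilizer of $\zeta_F$ is $H^F\rtimes Q_F$.

Any two elements of $\cP(\Omega)$ have a least upper bound. So the fixed poset of any subgroup is empty or directed, and in the latter case it is contractible. In particular, $\cP(G)$ is a model for $E_{\cF_0}W$.

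\begin{proposition}\label{prop:F0}
The orbits of the vertices $\zeta_F$ induce an isomorphism
\[
\bigoplus_{[F]\in G\backslash\FIN(G)}\Kbar_*(R[W_F])\xrightarrow{\ \cong\ }\cH_*^W(\cP(G)).
\]
\end{proposition}

\begin{proof}
Consider all pairs $(Q,\Omega)$ in which nonempty finite subsets of $\Omega$ have finite stabilizers. Let $\cP_j(\Omega)$ be the subposet of functions that take the value $*$ at most $j$ times. We show by induction on $j$, for all such pairs at once, that
\begin{equation}\label{eq:filtration}
\bigoplus_{[F],\ |F|\leq j}\Kbar_*(R[H^F\rtimes Q_F])\to\cH_*^{H^{(\Omega)}\rtimes Q}(\cP_j(\Omega))
\end{equation}
is bijective. For $j=0$ the complex is a single orbit with stabilizer $Q$, so this is clear.

Let $j\geq1$. The complex $\cP_j(\Omega)$ is obtained from $\cP_{j-1}(\Omega)$ by attaching a cone for each new vertex. The cone with apex $\zeta_F$ is $\cP(F)$, and its base is $\cP_{j-1}(F)$. The homology of the pair $(\cP_j(\Omega),\cP_{j-1}(\Omega))$ is therefore
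\[
\bigoplus_{[F],\ |F|=j}\cH_*^{H^F\rtimes Q_F}\bigl(\cP(F),\cP_{j-1}(F)\bigr).
\]
The homology of the cone $\cP(F)$ is $K_*(R[H^F\rtimes Q_F])$. By the induction hypothesis for $(Q_F,F)$ and Lemma \ref{lem:moebius}, the homology of its base injects into this group, with complement $\Kbar_*(R[H^F\rtimes Q_F])$. Hence the summands with $|F|=j$ in \eqref{eq:filtration} map isomorphically onto the homology of the pair. The long exact sequence of the pair thus breaks into short exact sequences, and the five lemma completes the induction. The proposition follows by passing to the colimit over $j$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ and $H$ be groups and let $R$ be a ring. For every $n\in\Z$, the inclusions $W_F\subseteq H\wr G$ induce a split injection
\begin{equation}\label{eq:main}
\bigoplus_{[F]\in G\backslash\FIN(G)}\Kbar_n(R[H^F\rtimes G_F])\to K_n(R[H\wr G]).
\end{equation}
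Its cokernel is isomorphic to $\bigoplus_{[c]\in G\backslash\PER(G,H)}\Nil_n(R;G_c)$.
\end{theorem}

\begin{proof}
We build a model for $E_\cF W$ by a pushout, as in \cite{LW}. Write $\cC^\times=\coprod_iW/V_i$. By Lemma \ref{lem:commensurator}, the index set is $G\backslash\PER(G,H)$, and the groups $V_i$ are isomorphic to the corresponding virtually cyclic groups $G_c$. Finite subgroups of $W$ lie in $\cF_0$ by Lemma \ref{lem:families}. So there are $W$-maps
\[
\cC^\times\longleftarrow\coprod_iW\times_{V_i}\underline EV_i\longrightarrow\cP(G),
\]
where the left one is the projection. Let $E$ be their double mapping cylinder. Its stabilizers lie in $\cF$. We check that $E^U$ is contractible for $U\in\cF$.

If $U$ is finite, the left map is a homotopy equivalence on $U$-fixed points. So $E^U\simeq\cP(G)^U$ is contractible.

If $U$ is infinite, then $E^U=\cP(G)^U\sqcup(\cC^\times)^U$. Suppose first that $U$ fixes some $[w]\in\cC^\times$. Then $U$ is commensurable with $\langle w\rangle$, so it fixes no other point of $\cC^\times$. It has infinite image in $G$, and by Lemma \ref{lem:commensurator}(1) it is not conjugate into $G$. Hence $U\notin\cF_0$, and $E^U$ is a point.

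Suppose next that $U$ fixes no point of $\cC^\times$. We have to show $U\in\cF_0$, and we may assume that $U$ is virtually cyclic. If $\pi(U)$ is finite, this is Lemma \ref{lem:families}. Otherwise $U$ fixes $[w]\in\cC$ for an element $w\in U$ of infinite order. Then $\omega_w=1$, and $U$ is conjugate into $G$ by Lemma \ref{lem:commensurator}(1).

Thus $E$ is a model for $E_\cF W$, and $\cH_*^W(E)\cong K_*(R[W])$ by Theorem \ref{thm:relative}. The Mayer--Vietoris sequence of $E$ reads
\[
\cdots\to\bigoplus_i\cH_n^{V_i}(\underline EV_i)\to\cH_n^W(\cP(G))\oplus\bigoplus_iK_n(R[V_i])\to K_n(R[W])\to\cdots.
\]
The second component of the first map is the sum of the split injections \eqref{eq:nil}. Hence $\cH_n^W(\cP(G))\to K_n(R[W])$ is split injective with cokernel $\bigoplus_i\Nil_n(R;V_i)$. Proposition \ref{prop:F0} finishes the proof.
\end{proof}

\begin{corollary}\label{cor:sharp}
Let $H\neq1$. The map \eqref{eq:main} is an isomorphism if and only if $\Nil_n(R;V)=0$ for every infinite virtually cyclic subgroup $V\subseteq G$. This condition holds if $R$ is regular and the orders of the finite subgroups of $G$ are invertible in $R$. It holds for all $R$ if $G$ is a torsion group.
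\end{corollary}

\begin{proof}
It suffices to show that every such $V$ is a stabilizer $G_c$. Let $g$ generate an infinite cyclic normal subgroup of $V$, and define $\epsilon\colon V\to\{\pm1\}$ by $vgv^{-1}=g^{\epsilon(v)}$. Choose $1\neq u\in H$. Put $\omega(v)=u^{\epsilon(v)}$ for $v\in V$, and $\omega=1$ outside $V$. Then $V$ fixes $c=[\omega,g]$. Since $G_c$ preserves $\supp\omega=V$, we have $G_c=V$.
\end{proof}

\begin{corollary}\label{cor:KN}
Let $G$ be any group and $H$ a finite group. Let $R$ be a regular commutative ring in which $|H|$ and the orders of the finite subgroups of $G$ are invertible. Then
\[
K_*(R[H\wr G])\cong\bigoplus_{[F]\in G\backslash\FIN(G)}K_*(I_R[H]^{\otimes F}\rtimes G_F).
\]
\end{corollary}

\begin{proof}
The Nil terms vanish, so it remains to identify the summands of \eqref{eq:main} for $F\neq\emptyset$. Put $I=I_R[H]$ and $Q=G_F$. The splitting $R[H]=R\times I$ gives $R[H^F]=\prod_{T\subseteq F}I^{\otimes T}$, and $Q$ permutes the factors. By Morita invariance,
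\[
K_*(R[H^F\rtimes Q])\cong\bigoplus_{[T]\in Q\backslash\FIN(F)}K_*(I^{\otimes T}\rtimes Q_T),
\]
where the $[T]$-component is given by cutting down a module with the unit of $I^{\otimes T}$. This component factors through $\rho_T$. On the other hand, $\rho_T$ kills the summand $[F]$ when $T\neq F$. Hence $\Kbar_*(R[H^F\rtimes Q])=K_*(I^{\otimes F}\rtimes Q)$.
\end{proof}

\begin{example}
Neither half of hypothesis (c) can simply be deleted, even when (a) and (b) hold. The map \eqref{eq:main} is not surjective in degree $1$ for $G=\Z$, $H=\Z/2$ and $R=\mathbb Q[x]/(x^2)$. The same is true for $G=\Z\times\Z/2$, $H=\Z/3$ and $R=\mathbb F_2$. This follows from Corollary \ref{cor:sharp}, since $\mathbb F_2[\Z/2]\cong\mathbb F_2[x]/(x^2)$, and the unit $1+xt$ is nontrivial in $NK_1(k[x]/(x^2))$ for any field $k$.
\end{example}

If $G$ is torsion-free, then $G_F$ is trivial for $F\neq\emptyset$, and $\Kbar_*(R[H^F])$ is the common kernel of the maps induced by the projections $H^F\to H^{F\setminus\{z\}}$. We define $\overline L{}_*^{\langle-\infty\rangle}(R[H^F])$ in the same way.

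\begin{corollary}\label{cor:torsionfree}
Let $G$ be a torsion-free group, $H$ any group and $R$ any ring. Then
\[
K_*(R[H\wr G])\cong K_*(R[G])\oplus\bigoplus_{[F]\neq[\emptyset]}\Kbar_*(R[H^F])\oplus\bigoplus_{G\backslash\PER(G,H)}NK_*(R)^2 .
\]
If $R$ is a ring with involution, then
\[
L_*^{\langle-\infty\rangle}(R[H\wr G])\cong L_*^{\langle-\infty\rangle}(R[G])\oplus\bigoplus_{[F]\neq[\emptyset]}\overline L{}_*^{\langle-\infty\rangle}(R[H^F]).
\]
In both formulas $[F]$ runs through the nonempty classes in $G\backslash\FIN(G)$.
\end{corollary}

\begin{proof}
All groups $G_c$ are infinite cyclic, so the first formula is Theorem \ref{thm:main}. Lemma \ref{lem:moebius} is needed here only for the trivial group $Q$, where its proof uses nothing but functoriality in group homomorphisms. The proofs of Proposition \ref{prop:F0} and Theorem \ref{thm:main} therefore apply to $L^{\langle-\infty\rangle}$, using the $L$-theoretic case of Theorem \ref{thm:relative}. The analogue of \eqref{eq:nil} for $V=\Z$ is an isomorphism by the Shaneson--Ranicki splitting \cite{Ranicki}, so there are no further terms.
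\end{proof}

\begin{thebibliography}{CEKN24}

\bibitem[Bar03]{BartelsDomain} A.~Bartels, \emph{On the domain of the assembly map in algebraic $K$-theory}, Algebr. Geom. Topol. \textbf{3} (2003), 1037--1050.

\bibitem[Bar17]{BartelsRel} A.~Bartels, \emph{Coarse flow spaces for relatively hyperbolic groups}, Compos. Math. \textbf{153} (2017), 745--779.

\bibitem[Bar18]{BartelsICM} A.~Bartels, \emph{$K$-theory and actions on Euclidean retracts}, Proceedings of the ICM 2018; arXiv:1801.00020.

\bibitem[BEL08]{BEL} A.~Bartels, S.~Echterhoff and W.~L\"uck, \emph{Inheritance of isomorphism conjectures under colimits}, in: $K$-theory and noncommutative geometry, Eur. Math. Soc., 2008, 41--70.

\bibitem[BFL14]{BFL} A.~Bartels, F.~T.~Farrell and W.~L\"uck, \emph{The Farrell--Jones conjecture for cocompact lattices in virtually connected Lie groups}, J. Amer. Math. Soc. \textbf{27} (2014), 339--388.

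\bibitem[BL12]{BL} A.~Bartels and W.~L\"uck, \emph{The Borel conjecture for hyperbolic and CAT(0)-groups}, Ann. of Math. \textbf{175} (2012), 631--689.

\bibitem[BLR08a]{BLRcover} A.~Bartels, W.~L\"uck and H.~Reich, \emph{Equivariant covers for hyperbolic groups}, Geom. Topol. \textbf{12} (2008), 1799--1882.

\bibitem[BLR08b]{BLR} A.~Bartels, W.~L\"uck and H.~Reich, \emph{The $K$-theoretic Farrell--Jones conjecture for hyperbolic groups}, Invent. Math. \textbf{172} (2008), 29--70.

\bibitem[BR07]{BR} A.~Bartels and H.~Reich, \emph{Coefficients for the Farrell--Jones conjecture}, Adv. Math. \textbf{209} (2007), 337--362.

\bibitem[CEKN24]{CEKN} S.~Chakraborty, S.~Echterhoff, J.~Kranz and S.~Nishikawa, \emph{$K$-theory of noncommutative Bernoulli shifts}, Math. Ann. \textbf{388} (2024).

\bibitem[CV86]{CV} R.~Cole and U.~Vishkin, \emph{Deterministic coin tossing with applications to optimal parallel list ranking}, Inform. and Control \textbf{70} (1986), 32--53.

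\bibitem[Dav98]{Davis} M.~W.~Davis, \emph{Buildings are CAT(0)}, in: Geometry and cohomology in group theory, London Math. Soc. Lecture Note Ser. 252, 1998, 108--123.

\bibitem[DL98]{DL} J.~F.~Davis and W.~L\"uck, \emph{Spaces over a category and assembly maps in isomorphism conjectures in $K$- and $L$-theory}, $K$-Theory \textbf{15} (1998), 201--252.

\bibitem[FJ93]{FJ} F.~T.~Farrell and L.~E.~Jones, \emph{Isomorphism conjectures in algebraic $K$-theory}, J. Amer. Math. Soc. \textbf{6} (1993), 249--297.

\bibitem[GP26]{GP} I.~Gkeneralis and S.~Prassidis, \emph{Combination theorems and the Farrell--Jones conjecture for graph products of pairs}, arXiv:2611.03847.

\bibitem[GPS88]{GPS} A.~Goldberg, S.~Plotkin and G.~Shannon, \emph{Parallel symmetry-breaking in sparse graphs}, SIAM J. Discrete Math. \textbf{1} (1988), 434--446.

\bibitem[GR13]{GR} G.~Gandini and H.~R\"uping, \emph{The Farrell--Jones conjecture for graph products}, Algebr. Geom. Topol. \textbf{13} (2013), 3651--3660.

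\bibitem[HR26]{HR} K.~Hilman and M.~Ramzi, \emph{Equivariant localizing motives and multiplicative norms on algebraic $K$-theory}, arXiv:2603.15873.

\bibitem[KM16]{KM} P.~H.~Kropholler and A.~Martino, \emph{Graph-wreath products and finiteness conditions}, J. Pure Appl. Algebra \textbf{220} (2016), 422--434.

\bibitem[KN24]{KN} J.~Kranz and S.~Nishikawa, \emph{Bernoulli shifts on additive categories and algebraic $K$-theory of wreath products}, arXiv:2401.14806.

\bibitem[Kno19]{Knopf} S.~Knopf, \emph{Acylindrical actions on trees and the Farrell--Jones conjecture}, Groups Geom. Dyn. \textbf{13} (2019), 633--676.

\bibitem[Kri82]{Krieger} W.~Krieger, \emph{On the subsystems of topological Markov chains}, Ergodic Theory Dynam. Systems \textbf{2} (1982), 195--202.

\bibitem[Li19]{Li} X.~Li, \emph{$K$-theory for generalized Lamplighter groups}, Proc. Amer. Math. Soc. \textbf{147} (2019), 4371--4378.

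\bibitem[LR05]{LR} W.~L\"uck and H.~Reich, \emph{The Baum--Connes and the Farrell--Jones conjectures in $K$- and $L$-theory}, in: Handbook of $K$-theory, Springer, 2005, 703--842; numbering as in arXiv:math/0402405.

\bibitem[LW12]{LW} W.~L\"uck and M.~Weiermann, \emph{On the classifying space of the family of virtually cyclic subgroups}, Pure Appl. Math. Q. \textbf{8} (2012), 497--555.

\bibitem[Mag39]{Magnus} W.~Magnus, \emph{On a theorem of Marshall Hall}, Ann. of Math. \textbf{40} (1939), 764--768.

\bibitem[Mei96]{Meier} J.~Meier, \emph{When is the graph product of hyperbolic groups hyperbolic?}, Geom. Dedicata \textbf{61} (1996), 29--41.

\bibitem[NR98]{NR} G.~A.~Niblo and L.~D.~Reeves, \emph{The geometry of cube complexes and the complexity of their fundamental groups}, Topology \textbf{37} (1998), 621--633.

\bibitem[Ran92]{Ranicki} A.~Ranicki, \emph{Lower $K$- and $L$-theory}, London Math. Soc. Lecture Note Ser. 178, 1992.

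\bibitem[Rol98]{Roller} M.~Roller, \emph{Poc sets, median algebras and group actions}, Habilitationsschrift, Regensburg, 1998.

\bibitem[Sag95]{Sageev} M.~Sageev, \emph{Ends of group pairs and non-positively curved cube complexes}, Proc. London Math. Soc. \textbf{71} (1995), 585--617.

\bibitem[Weg12]{Wegner} C.~Wegner, \emph{The $K$-theoretic Farrell--Jones conjecture for CAT(0)-groups}, Proc. Amer. Math. Soc. \textbf{140} (2012), 779--793.

\end{thebibliography}

\end{document}
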